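# Exact Bayesian limits for regression with orthogonally invariant designs and general priors

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the limiting mutual information and minimum mean-square error (MMSE) of high-dimensional Bayesian linear regression for every finite-variance stationary ergodic prior and every right-orthogonally invariant design with a limiting spectrum of finite mean. The information formula holds at every noise level, and the MMSE formula at all but countably many. For i.i.d. priors this proves the replica conjecture of Takeda–Uda–Kabashima and Tulino–Caire–Verdú–Shamai, previously known for special ensembles or at high temperature. It also shows that the lower information dimension rate is the exact sampling threshold for stable recovery, without mixing assumptions. These results follow from one theorem about a Haar rotation followed by a memoryless channel. That theorem also gives the mutual information of generalized linear models and of multilayer networks with orthogonally invariant weights.

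## 1. The problem and previous results

A vector $X\in\mathbb R^n$ with known law is observed through $y=AX+\text{noise}$. Jalali and Maleki [1] ask how well $X$ can be estimated when it comes from a process with memory. Under mixing assumptions, they show that sampling rates above an information dimension suffice for noiseless recovery. They leave open the exact performance of the Bayes estimator and the optimality of this rate. The best subsequent results are as follows.

**Gaussian designs.** For i.i.d. priors, the replica formula was proved by Reeves–Pfister [2] and Barbier–Macris–Dia–Krzakala [3]. It was extended to nonlinear channels in [4]. For Markov and hidden Markov priors, Truong [5] gives a nonrigorous replica prediction.

**Orthogonally invariant designs.** A formula for i.i.d. priors was predicted by Takeda–Uda–Kabashima [6] and Tulino–Caire–Verdú–Shamai [7]. Barbier–Macris–Maillard–Krzakala [8] proved it for matrix products with an i.i.d. Gaussian factor. Li–Fan–Sen–Wu [9] proved it when the spectrum of $A^\top A$ lies in a sufficiently short interval. The general case is stated as a conjecture in [9,10].

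**Nonlinear observations.** Replica formulas for invariant designs were predicted by Kabashima [11] and, for multilayer networks, by Gabrié et al. [12]. The proofs in [12,13,14] require Gaussian matrix factors. Recent all-temperature results for Haar disorder [15] concern spin glasses and perceptrons without a planted signal.

**Sampling thresholds.** Rates above the upper information dimension rate are achievable [16,17]. Gutman–Śpiewak [18] prove a noiseless converse for Gaussian designs and $\psi^*$-mixing sources with regular local dimensions.

We remove the restrictions on independence, spectrum and temperature together. The proof replaces Gaussian observations of a rotated signal by the actual observations, one coordinate at a time. It draws on the measurement increments of [2], the interpolation of [4], the contact-point arguments of the Hamilton–Jacobi approach to inference [19], and Costa's concavity of entropy power [20].

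## 2. Results

Logarithms are natural. The letter $G$ denotes fresh standard Gaussian noise, and $W_p$ is the Wasserstein distance. The dimension may run through any sequence tending to infinity. All spaces are standard Borel.

A *source* is a sequence of pairs $(X,S)$, where $X\in\mathbb R^n$ and $S$ is side information known to the observer, possibly trivial. The information density of an observation $Y$ is
$$\iota(X;Y\mid S)=\log\frac{dP_{Y\mid X,S}}{dP_{Y\mid S}}(Y).$$
Its mean is $I(X;Y\mid S)$, so $L^1$ convergence of $\iota/n$ implies convergence of the normalized mutual information.

**Definition.** A source has *profile* $(\rho,i)$, with $0<\rho<\infty$, if for every $s\ge0$,
$$\frac{|X|^2}{n}\to\rho,\qquad \frac1n\,\iota(X;\sqrt sX+G\mid S)\to i(s)\qquad\text{in }L^1 .$$

A channel $(Q_z)_{z\in\mathbb R}$ is *admissible* if $D(Q_z\|Q^*)\le C(1+z^2)$ for some probability measure $Q^*$ and constant $C$. Examples are all channels with finitely many outputs, such as $\operatorname{sign}z$, and the channels $z+G$ and $z^2+G$.

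For $v\in[0,\rho]$, let $\omega\sim N(0,\rho-v)$, $Z=\omega+\sqrt vG$ and $Y\sim Q_Z$. Define $\psi(v)=I(Z;Y\mid\omega)$ and
$$R(v)=\sup_{s\ge0}\Big\{i(s)-\tfrac12\log(1+sv)\Big\},\qquad 
\Phi(s)=\max_{0\le v\le\rho}\Big\{\psi(v)-\tfrac12\log(1+sv)\Big\}.$$

**Theorem 1 (main theorem).** Let the source have profile $(\rho,i)$ and let $Q$ be admissible. Let $O$ be an independent Haar orthogonal matrix, and let $Y_j\sim Q_{(OX)_j}$, $j\le n$, be conditionally independent. Then, in $L^1$,
$$\frac1n\,\iota(X;Y\mid S,O)\longrightarrow F:=\inf_{s\ge0}\{i(s)+\Phi(s)\}=\min_{0\le v\le\rho}\{R(v)+\psi(v)\}.\tag{1}$$

An *invariant design with spectrum $\nu$* is a random $m\times n$ matrix $A$, independent of the source, with two properties:

- $AO$ has the law of $A$ for every orthogonal $O$.
- The empirical eigenvalue law $\nu_n$ of $A^\top A$ satisfies $\mathbb E W_1(\nu_n,\nu)\to0$, where $\nu\ne\delta_0$ has finite mean.

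Put
$$\psi_\nu(v)=\frac12\int\log(1+\lambda v)\,d\nu(\lambda),\qquad M(v)=\int\frac{v}{1+\lambda v}\,d\nu(\lambda).$$

**Theorem 2 (linear regression).** Let the source have profile $(\rho,i)$. Let $y=AX+G$, where $A$ is an invariant design with spectrum $\nu$.

(a) In $L^1$,
$$\frac1n\,\iota(X;y\mid S,A)\to F(\nu):=\min_{0\le v\le\rho}\{R(v)+\psi_\nu(v)\}.$$

(b) Let $v_-$ and $v_+$ be the least and greatest minimizers, and let $\mathrm{mmse}_n=n^{-1}\mathbb E|X-\mathbb E[X\mid y,S,A]|^2$. Then
$$M(v_-)\le\liminf_n \mathrm{mmse}_n\le\limsup_n \mathrm{mmse}_n\le M(v_+).$$
If $A$ is replaced by $\sqrt\beta A$, then $v_-=v_+$ for all but countably many $\beta>0$.

(c) For a nonconstant i.i.d. prior of finite variance, $F(\nu)$ is the minimum of $i(s)+\psi_\nu(v)-\frac12\log(1+sv)$ over the positive solutions of
$$\operatorname{mmse}(X_1\mid\sqrt sX_1+G)=\frac v{1+sv}=M(v).\tag{2}$$

Part (c) is the formula conjectured in [9]; the change of variables is given in Section 6.

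For a stationary process, write $[x]_b=2^{-b}\lfloor2^bx\rfloor$ and let $\bar H$ denote entropy rate. The *lower information dimension rate* [17] is
$$\underline d=\liminf_{b\to\infty}\frac{\bar H([X]_b)}{b\log2}.$$

**Theorem 3 (stationary sources).** Let $X$ consist of the first $n$ terms of a stationary ergodic process with $0<\mathbb EX_1^2<\infty$. Then $X$ has a profile, so Theorems 1 and 2 apply.

Moreover, let $y=AX+\sigma G$ for an invariant design with spectrum $\nu$, and put $\delta=\nu((0,\infty))$.

- If $\delta>\underline d$, then $\lim_{\sigma\downarrow0}\limsup_n\mathrm{mmse}_n=0$.
- If $\delta<\underline d$, then $\inf_{\sigma>0}\liminf_n\mathrm{mmse}_n>0$.

For i.i.d. $N(0,1/n)$ designs with $m\le n$, $\delta$ is the sampling rate $\lim m/n$. A decoder can add its own noise, so $\delta>\underline d$ also suffices for noiseless recovery in mean square. The rate $\underline d$ is at most each of the rates $\bar d_k$ of [1]. It is strictly smaller for band-limited Gaussian processes [17].

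**Theorem 4 (generalized linear models and networks).** Let the source have profile $(\rho,i)$. Let $A$ be an invariant design with spectrum $\nu$ whose law is also left-orthogonally invariant, with $m/n\to\alpha\in(0,\infty)$. Put $\rho'=\rho\alpha^{-1}\int\lambda\,d\nu$.

(a) Let $Y_j\sim Q_{(AX)_j}$ be conditionally independent, with $Q$ admissible. Define $\psi$ and $\Phi$ using $\rho'$. Then, in $L^1$,
$$\frac1n\,\iota(X;Y\mid S,A)\to\inf_{s\ge0,\ 0\le u\le\rho}\Big\{R(u)+\frac12\int\log(1+su\lambda)\,d\nu(\lambda)+\alpha\Phi(s)\Big\}.\tag{3}$$

(b) Let $\varphi$ be measurable, not zero almost everywhere, and satisfy $|\varphi(z)|\le C(1+|z|)$. Then $\varphi(AX)$, with $\varphi$ applied coordinatewise and with side information $(S,A)$, has a profile. Its second moment is $\mathbb E\varphi(\sqrt{\rho'}G)^2$. Its information function at $s$ is $\alpha^{-1}$ times the limit (3) for the channel $\sqrt s\,\varphi(z)+G$.

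Iterating (b) gives the mutual information of a network of any fixed depth with independent weight matrices of this kind.

These results are information-theoretic, and we claim no efficient algorithm. The converse in Theorem 3 takes $n\to\infty$ before $\sigma\to0$, so it complements the exactly noiseless converse of [18].

## 3. Preliminaries

We use the following standard facts.

- Mutual information is weakly lower semicontinuous and is the supremum of its values over finite quantizations [21].
- If $U$ has covariance $\Sigma$, then $I(U;\sqrt hU+G)\le\frac12\log\det(\mathrm{Id}+h\Sigma)$ [21].
- For square-integrable $U$, the function $s\mapsto I(U;\sqrt sU+G\mid S)$ is concave, with derivative half the MMSE. This is the I-MMSE identity [22].
- A function on $SO(n)$ that is $L$-Lipschitz in Frobenius norm has Haar variance at most $CL^2/n$ [23].

Also, independent Gaussian observations of strengths (signal-to-noise ratios) $s$ and $h$ are equivalent to one of strength $s+h$, by sufficiency.

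### 3.1 Comparing experiments

**Lemma 5.** Consider experiments with finite mutual information.

(a) If additional data change the information density from $\iota$ to $\iota'$, then $\mathbb E|\iota'-\iota|\le\mathbb E(\iota'-\iota)+2$.

(b) Suppose that, given $X$ and the old data, the additional data are independent with laws $P_j$. If the laws $P_j^*$ depend only on the old data, then $\mathbb E(\iota'-\iota)\le\sum_j\mathbb ED(P_j\|P_j^*)$.

(c) Let $B$ be an event determined by $(X,S)$. Let $\iota^B$ be the information density for the source conditioned on $B$. Then
$$\mathbb E\big[|\iota-\iota^B|\,\big|\,B\big]\le2\log(1/\mathbb P(B)).$$

*Proof.* Any random variable $\Delta$ satisfies
$$\mathbb Ee^{-\Delta}\le1\quad\Longrightarrow\quad\mathbb E|\Delta|\le\mathbb E\Delta+2,\tag{4}$$
because $\Delta^-\le e^{-\Delta}$. This applies to the conditional log-likelihood ratio $\iota'-\iota$ and proves (a).

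In (b), the right side exceeds the left by the expected divergence of the predictive law of the new data from $\prod_j P_j^*$.

For (c), Bayes' rule gives, on $B$,
$$\iota-\iota^B=\log\mathbb P(B\mid\text{all data})-\log\mathbb P(B\mid S).$$
Each logarithm is nonpositive. By nonnegativity of divergence, each has mean at least $\log\mathbb P(B)$ given $B$. ∎

Write $Z=OX$, so that $\mathbb EZ_j^2=\mathbb E|X|^2/n$. By (b), an admissible output from $Z_j$ adds at most $C(1+\mathbb EZ_j^2)$ to the information. A Gaussian observation of $Z_j$ of strength $h$ adds at most $h\mathbb EZ_j^2/2$.

By (a), if two experiments with informations $I,I'$ are both contained in a third with information $I''$, then
$$W_1(\operatorname{law}\iota,\operatorname{law}\iota')\le(I''-I)+(I''-I')+4.\tag{5}$$

### 3.2 Concavity and duality

**Lemma 6.** The functions $e^{2i}$ on $[0,\infty)$ and $e^{2\psi}$ on $[0,\rho]$ are continuous, nondecreasing, concave, and equal to $1$ at $0$. Also $e^{2i(s)}\le1+\rho s$. The two expressions in (1) are equal.

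*Proof.* For square-integrable $U\in\mathbb R^d$, put $a(s)=\exp\big(\frac2dI(U;\sqrt sU+G\mid S)\big)$, and let $r(s)$ be the MMSE per coordinate. The Gaussian bound, Jensen's inequality and I-MMSE give
$$a(s+h)\le a(s)(1+hr(s))=a(s)+ha'(s)\qquad(h\ge0).$$
Thus, for each fixed $b$, the slope $(a(b)-a(s))/(b-s)$ has nonpositive derivative in $s<b$. So $a$ is concave. Taking $U=X$ and passing to the limit gives the claims about $i$.

Next let $Z\sim N(0,\rho)$, $Y\sim Q_Z$ and $T=\sqrt\tau Z+G$, where $\tau=1/v-1/\rho$. Then
$$\psi(v)=I(Z;Y\mid T)=I(Z;Y)+I(Z;T\mid Y)-\tfrac12\log(\rho/v).$$
Hence $e^{2\psi(v)}$ is a constant times $v\,a(1/v-1/\rho)$, where $a$ corresponds to $U=Z$ and $S=Y$. This is a perspective of a concave function, so it is concave and continuous on $(0,\rho]$. The identity $\psi(v)=I(Z;Y)-I(T;Y)$ gives monotonicity by data processing. It gives $\psi(0+)=0$ by lower semicontinuity.

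For the duality, set
$$K(s,v)=i(s)+\psi(v)-\tfrac12\log(1+sv).$$
Given $s_0>0$, take a supporting line $c_0+c_1s$ of $e^{2i}$ at $s_0$. It has $c_0\ge1$ and $0\le c_1\le\rho$. With $v_0=c_1/c_0$, the point $s_0$ maximizes $K(\cdot,v_0)$. Therefore $\inf_v\sup_sK\le\max_vK(s_0,v)$. This extends to $s_0=0$ by continuity.

Conversely, given $v_0>0$, a supporting line of $e^{2\psi}$ with nonnegative slope gives $s_0\ge0$ such that $v_0$ maximizes $K(s_0,\cdot)$. Therefore $\inf_s\max_vK\le\sup_sK(s,v_0)$. This also holds for $v_0=0$, because $\Phi(s)\to0$ as $s\to\infty$.

The minimum in (1) is attained because $R$ is lower semicontinuous. ∎

## 4. Proof of Theorem 1: the core case

Throughout this section we make two extra assumptions, which Section 5 removes.

- The source is *thin*: $\big||X|^2/n-\rho\big|\le\epsilon_n$ almost surely, where $\epsilon_n\to0$.
- The channel is *smooth*: its output alphabet is finite, and each $\log q(y\mid\cdot)$ is bounded and Lipschitz, where $q(y\mid z)=Q_z(\{y\})$.

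Constants may depend on $\rho$, the channel and an upper bound for $s$, but not on $n$ or $k$.

For $0\le k\le n$ and $s\ge0$, let $\mathcal E(k,s)$ be the experiment that reveals $S$, $O$ and
$$Y_j\sim Q_{Z_j}\quad(j\le k),\qquad T_j=\sqrt sZ_j+G_j\quad(j>k).$$
Let $\iota_{k,s}$ be its information density and $I_k(s)=\mathbb E\iota_{k,s}$. The case $k=0$ is Gaussian denoising, and $k=n$ is the target. By (5),
$$W_1(\operatorname{law}\iota_{k,s},\operatorname{law}\iota_{k',s'})\le C\big(|k-k'|+n|s-s'|+1\big).\tag{6}$$

### 4.1 Concentration given the signal

**Lemma 7.** Put $J_{k,s}=\mathbb E[\iota_{k,s}\mid X,S]$. Almost surely, $0\le J_{k,s}\le Cn$ and $\operatorname{Var}(\iota_{k,s}\mid X,S)\le Cn$.

*Proof.* Fix $X=x$ and $S$, and let $P$ be the law of $X$ given $S$. Then $\iota_{k,s}=-\log\int e^{H(x')}P(dx')$, where
$$H(x')=\sum_{j\le k}\log\frac{q(Y_j\mid(Ox')_j)}{q(Y_j\mid(Ox)_j)}-\sum_{j>k}\Big[\frac s2(O(x-x'))_j^2+\sqrt s\,G_j(O(x-x'))_j\Big].$$
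Here $|x|,|x'|\le C\sqrt n$. The quantity $J_{k,s}$ is an average of divergences, so it is nonnegative. Jensen's inequality gives the upper bound.

Changing one $Y_j$ changes $\iota_{k,s}$ by at most $C$, and $\iota_{k,s}$ is $C\sqrt n$-Lipschitz in $G$. The Efron–Stein and Gaussian Poincaré inequalities therefore bound its variance given $O$ by $Cn$.

With $Y$ and $G$ fixed, replacing $O$ by $O'$ changes $H$ uniformly by at most $C(n+\sqrt n|G|)\|O-O'\|_F$. The outputs $Y$ under $O$ and $O'$ can be coupled so that the expected number of disagreements is at most
$$C\sum_j|((O-O')x)_j|\le Cn\|O-O'\|_F.$$
So the mean of $\iota_{k,s}$ given $O$ is $Cn$-Lipschitz in $O$, and its variance on $SO(n)$ is at most $Cn$. For $n\ge3$, some two rows use the same channel. Swapping them preserves this conditional mean, so it has the same law on both components of $O(n)$. ∎

### 4.2 Reduction to a deterministic limit

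Consider the following hypothesis.

**(H)** There is a deterministic function $f$ on $[0,1]\times[0,\infty)$ such that $\iota_{k,s}/n\to f(t,s)$ in $L^1$ whenever $k/n\to t$.

**Lemma 8.** It suffices to prove that $f(1,0)=F$ for every thin source satisfying (H) with $f(0,\cdot)=i$.

*Proof.* Suppose the conclusion of Theorem 1 fails. By Lemma 7, there is $\varepsilon>0$ such that, along a subsequence,
$$\mathbb P(|J_{n,0}/n-F|>\varepsilon)>\varepsilon.$$
Enumerate the rational points $(t_a,s_a)$ of the domain and put $U_a=J_{\lfloor t_an\rfloor,s_a}/n$. Each $U_a$ lies in a fixed bounded interval. If $t_a=0$, then $U_a\to i(s_a)$ in probability.

Choose $\ell_n\to\infty$ so slowly that the following two statements hold.

- With probability at least $\varepsilon/2$, we have $|J_{n,0}/n-F|>\varepsilon$ and also $|U_a-i(s_a)|\le1/\ell_n$ for all $a\le\ell_n$ with $t_a=0$.
- The range of $(U_a)_{a\le\ell_n}$ is covered by at most $n$ cubes of side $1/\ell_n$.

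The event in the first statement then contains an event $B_n$, determined by $(X,S)$ and of probability at least $\varepsilon/(2n)$, on which $(U_a)_{a\le\ell_n}$ stays in one cube. Along a further subsequence, each $U_a$ converges uniformly on $B_n$ to a constant $f(t_a,s_a)$.

Condition the source on $B_n$. It remains thin. By Lemma 5(c), its information densities differ from the original ones by $O(\log n)$ in conditional $L^1$. By Lemma 7, after normalization they converge in $L^1$ to $f(t_a,s_a)$. Estimate (6), applied to the conditioned source, extends this to (H).

We obtain $f(0,\cdot)=i$ and $|f(1,0)-F|\ge\varepsilon$, contradicting the assumed statement. ∎

Assume (H) from now on. By (6) and I-MMSE, $f$ is locally Lipschitz. It is concave and nondecreasing in $s$, with slope at most $(1-t)\rho/2$. In particular, $f(1,s)$ does not depend on $s$.

### 4.3 The effect of replacing one observation

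The next proposition holds at *every* point of differentiability in $s$. The lower bound in Section 4.4 needs this.

**Proposition 9.** Let $0<t<1$ and $s>0$. Suppose $f(t,\cdot)$ is differentiable at $s$, and put $r=2\partial_sf(t,s)/(1-t)$. Then $sr<1$, and $v=r/(1-sr)$ lies in $[0,\rho]$. Moreover, $f(\cdot,s)$ is differentiable at $t$, with
$$\partial_tf(t,s)=\psi(v)-\tfrac12\log(1+sv).\tag{7}$$

*Proof.* We show that $I_{k+1}(s)-I_k(s)$ tends to the right side of (7) along every sequence with $n\to\infty$ and $k/n\to t$. It follows that these increments are uniformly close to that value when $n$ is large and $k/n$ is near $t$. Summing them gives (7).

*Step 1: the remaining rows are still uniform.* Let $o_1,\dots,o_n$ be the rows of $O$. Let $\Pi$ be the projection onto $\{o_1,\dots,o_k\}^\perp$, and put
$$\widetilde T=\sum_{j>k}T_jo_j=\sqrt s\,\Pi X+\widetilde G,\qquad \mathcal F=\sigma(S,o_1,\dots,o_k,Y_1,\dots,Y_k,\widetilde T).$$
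Given $X,S,O,Y_1,\dots,Y_k$, the vector $\widetilde G$ has law $N(0,\Pi)$, which depends only on the first $k$ rows. Hence, given $X$ and $\mathcal F$, the frame $(o_{k+1},\dots,o_n)$ is a uniform orthonormal basis of the range of $\Pi$. In particular, the posterior of $X$ in $\mathcal E(k,s)$ is its law given $\mathcal F$.

Let $\xi=\Pi(X-\mathbb E[X\mid\mathcal F])$ and $\Sigma=\mathbb E[\xi\xi^\top\mid\mathcal F]$. By I-MMSE, $\mathbb E|\xi|^2=2I_k'(s)$. Derivatives of converging concave functions converge wherever the limit is differentiable. Therefore $\mathbb E|\xi|^2/(n-k)\to r$.

*Step 2: posterior errors have fixed length and are nearly orthogonal.* Fix $h>0$. Add the observation $T'=\sqrt h\,\Pi X+G'$ with fresh noise $G'\sim N(0,\Pi)$. The resulting experiment is equivalent to $\mathcal E(k,s+h)$. By (H), the increase $\Delta$ in information density satisfies
$$\Delta/n\to f(t,s+h)-f(t,s)\quad\text{in }L^1.$$
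Let $\Lambda$ be the log-likelihood ratio, evaluated at $T'$, of the law of $T'$ given $\mathcal F$ against $N(\sqrt h\,\Pi\,\mathbb E[X\mid\mathcal F],\Pi)$. Expanding the Gaussian densities gives
$$\Delta=\frac h2|\xi|^2+\sqrt h\langle\xi,G'\rangle-\Lambda.\tag{8}$$
Taking expectations, $\mathbb E\Lambda/n\to h\eta(h)$, where
$$\eta(h)=\partial_sf(t,s)-\frac{f(t,s+h)-f(t,s)}h\longrightarrow0\quad\text{as }h\downarrow0.$$
By (4), $\mathbb E|\Lambda-\mathbb E\Lambda|\le2\mathbb E\Lambda+2$. Also $\mathbb E|\langle\xi,G'\rangle|=O(\sqrt n)$. Centering (8) therefore gives
$$\limsup_n\frac1n\,\mathbb E\big||\xi|^2-\mathbb E|\xi|^2\big|\le4\eta(h).$$

Next apply the Gaussian bound, using $\log(1+x)\le x$ for all eigenvalues except the largest:
$$2\mathbb E\Delta\le\mathbb E\log\det(\mathrm{Id}+h\Sigma)\le\mathbb E\big[h\operatorname{tr}\Sigma-h\|\Sigma\|_{\rm op}+\log(1+h\|\Sigma\|_{\rm op})\big].$$
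Since $\operatorname{tr}\Sigma\le Cn$, this and (8) give $\limsup_n\mathbb E\|\Sigma\|_{\rm op}/n\le2\eta(h)$.

Let $\xi'$ be a conditionally independent copy of $\xi$ given the data of $\mathcal E(k,s)$. Then
$$\mathbb E\langle\xi,\xi'\rangle^2=\mathbb E\operatorname{tr}\Sigma^2\le Cn\,\mathbb E\|\Sigma\|_{\rm op}.$$
Letting $h\downarrow0$, we conclude that
$$\frac{|\xi|^2}{n-k}\to r,\qquad\frac{\langle\xi,\xi'\rangle}{n-k}\to0\qquad\text{in probability}.\tag{9}$$

*Step 3: the next coordinate has a Gaussian posterior.* This is the two-copy argument for random projections [24]. Given $\mathcal F,\xi,\xi'$, the row $o_{k+1}$ is uniform on the unit sphere of the range of $\Pi$. Writing it as a normalized Gaussian vector and using (9), we get
$$(\langle o_{k+1},\xi\rangle,\langle o_{k+1},\xi'\rangle)\Rightarrow N(0,r\,\mathrm{Id}_2).$$
Let $\pi_n$ be the posterior law of $Z_{k+1}$ in $\mathcal E(k,s)$. Let $\chi_n$ be the characteristic function of $\pi_n$ centered at its mean. The last display gives $\mathbb E\chi_n(u)\to e^{-ru^2/2}$ and $\mathbb E|\chi_n(u)|^2\to e^{-ru^2}$. Hence
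$$\chi_n(u)\to e^{-ru^2/2}\quad\text{in }L^2\text{ for every }u.\tag{10}$$

*Step 4: remove the observation of that coordinate.* Let $\mu_n$ be the law of $Z_{k+1}$ given all the data of $\mathcal E(k,s)$ except $T_{k+1}$. Bayes' rule says
$$\pi_n(dz)\propto e^{-(T_{k+1}-\sqrt sz)^2/2}\mu_n(dz).\tag{11}$$
We have $\mathbb E\int z^4d\mu_n=\mathbb EZ_{k+1}^4\le C$. So the pairs $(\mu_n,T_{k+1})$ are tight when measures carry the $W_2$ topology. Let $(\mu,T)$ be any subsequential limit in law.

The mean and characteristic function of the measure in (11) are continuous functions of the pair. By (10) at rational $u$, the measure proportional to $e^{-(T-\sqrt sz)^2/2}\mu(dz)$ is almost surely Gaussian with variance $r$.

If $r=0$, then $\mu$ is a point mass. If $r>0$, then $\mu$ has density proportional to $\exp(-(1/r-s)z^2/2+bz)$ for a random $b$, and integrability forces $sr<1$. In both cases $\mu=N(\omega,v)$ for a random $\omega$, with $v=r/(1-sr)$.

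Since $Z_{k+1}\Rightarrow N(0,\rho)$, we have $\mathbb E\mu=N(0,\rho)$. The characteristic function of $\omega$ is therefore $e^{-(\rho-v)u^2/2}$. Thus $v\le\rho$ and $\omega\sim N(0,\rho-v)$. This identifies the limit law of $\mu_n$.

Let $\mathcal I_Q(\mu)$ and $\mathcal I_s(\mu)$ be the mutual informations of $Q$ and of the Gaussian channel of strength $s$, with input law $\mu$. By the chain rule,
$$I_{k+1}(s)-I_k(s)=\mathbb E\,\mathcal I_Q(\mu_n)-\mathbb E\,\mathcal I_s(\mu_n).$$
The functional $\mathcal I_Q$ is bounded and continuous, so the first term tends to $\psi(v)$.

The functional $\mathcal I_s$ is lower semicontinuous and at most $\frac12\log(1+s\operatorname{Var}\mu)$, with equality for Gaussians. It is therefore $W_2$-continuous at Gaussians. The fourth-moment bound makes $\mathcal I_s(\mu_n)$ uniformly integrable. So the second term tends to $\frac12\log(1+sv)$. ∎

### 4.4 Solving the equation

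**Upper bound.** By concavity and Fubini's theorem, for almost every $s$, Proposition 9 applies at almost every $t$. It gives $\partial_tf(t,s)\le\Phi(s)$. Hence
$$f(1,0)=f(1,s)\le i(s)+\Phi(s)$$
for almost every $s$, and then for every $s$ by continuity. Thus $f(1,0)\le F$.

**Lower bound.** Fix $\varepsilon>0$. Define $\psi_\varepsilon$ on $[0,\rho+1]$ and $\Phi_\varepsilon$ on $[0,\infty)$ by
$$e^{2\psi_\varepsilon(v)}=e^{2\psi(\min(v,\rho))}+\varepsilon(1-e^{-v}),\qquad 
\Phi_\varepsilon(s)=\max_{0\le v\le\rho+1}\Big\{\psi_\varepsilon(v)-\tfrac12\log(1+sv)\Big\}.$$
Then $\Phi_\varepsilon\ge\Phi$, and $\psi_\varepsilon\le\psi+\varepsilon/2$ on $[0,\rho]$.

By Lemma 6, $e^{2\psi_\varepsilon}$ is strictly concave and strictly increasing. A maximizer in the definition of $\Phi_\varepsilon(s)$ is a point where this function touches the line $v\mapsto e^{2\Phi_\varepsilon(s)}(1+sv)$, which lies above it. The maximizer $v_s$ is therefore unique. By the envelope theorem,
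$$\Phi_\varepsilon'(s)=-\frac{v_s}{2(1+sv_s)}.$$
At $s=0$ we have $v_0=\rho+1$. For a smooth channel, $\psi(v)\le\mathbb ED(Q_Z\|Q_\omega)\le Cv$. Hence $v_s=0$ for all $s$ beyond some $\bar s$.

Define
$$g(t,s)=f(t,s)+(1-t)\Phi_\varepsilon(s),\qquad g_*(t)=\min_{s\ge0}g(t,s).$$
The function $g(t,\cdot)$ is nondecreasing beyond $\bar s$. So the minimum is attained in $[0,\bar s]$, and $g_*$ is Lipschitz. For $t<1$, the right derivative of $g(t,\cdot)$ at $0$ is at most $-(1-t)/2$, so every minimizer is positive.

Take $t\in(0,1)$ at which $g_*$ is differentiable, and let $s>0$ be a minimizer. A sum of a concave function and a differentiable function can have an interior minimum only where the concave function is differentiable. Therefore
$$\partial_sf(t,s)=\frac{1-t}2\cdot\frac{v_s}{1+sv_s}.$$
Proposition 9 applies with $v=v_s$, and in particular $v_s\le\rho$. Since $g(\cdot,s)$ touches $g_*$ from above at $t$,
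$$g_*'(t)=\partial_tg(t,s)=\psi(v_s)-\psi_\varepsilon(v_s)\ge-\varepsilon/2.$$
Integrating,
$$f(1,0)=g_*(1)\ge g_*(0)-\varepsilon/2\ge F-\varepsilon/2.$$
Letting $\varepsilon\downarrow0$ completes the core case.

## 5. Proof of Theorem 1: the general case

**General channels.** Keep the source thin, and let $Q$ be admissible. Given $|X|$, the density of $Z_j$ is proportional to $(1-z^2/|X|^2)_+^{(n-3)/2}$. Hence, for large $n$, both the law of $Z_j$ and $N(0,\rho)$ are at most $C_0\,N(0,2\rho)$ as measures, with $C_0$ an absolute constant.

Let $Z^\circ\sim N(0,2\rho)$ and $Y^\circ\sim Q_{Z^\circ}$, and fix $\varepsilon>0$. Since $I(Z^\circ;Y^\circ)<\infty$, some finite-valued map $\kappa$ satisfies
$$I(Z^\circ;Y^\circ\mid\kappa(Y^\circ))\le\varepsilon.$$
Apply Lemma 5(b), using the law of $Y^\circ$ given $\kappa(Y^\circ)$ as reference. By the domination above, replacing every $Y_j$ by $\kappa(Y_j)$ loses at most $C_0\varepsilon n$ information. The same argument shows that it changes $\psi$ uniformly by at most $C_0\varepsilon$.

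Now convolve the finitely many transition probabilities with a narrow Gaussian, and mix in a small multiple of the uniform distribution. The new channel is smooth, and it is arbitrarily close to the quantized channel in $L^1(N(0,2\rho))$. Couple the two outputs maximally given the input. By domination and Fano's inequality, we can arrange that each has conditional entropy at most $\varepsilon$ given the other. Compare both experiments with the one that observes both outputs.

By (5), these two modifications together change the law of $\iota/n$ by at most $(C_0+2)\varepsilon+o(1)$ in $W_1$. They change $\psi$ uniformly, and hence $F$, by at most $(C_0+1)\varepsilon$. Letting $\varepsilon\downarrow0$ proves the theorem for thin sources.

**General sources.** Choose $\epsilon_n\to0$ so that $B=\{||X|^2/n-\rho|\le\epsilon_n\}$ has probability tending to one. By Lemma 5(c), the source conditioned on $B$ has the same profile. The thin case and Lemma 5(c) then give $\mathbb E[|\iota/n-F|\mathbf 1_B]\to0$.

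Applying all three parts of Lemma 5 to the source conditioned on $B^c$ gives
$$\mathbb E[|\iota|\mathbf 1_{B^c}]\le C\,\mathbb E[(n+|X|^2)\mathbf 1_{B^c}]+O(1)=o(n).$$
This proves Theorem 1. ∎

## 6. Proof of Theorem 2

By the singular value decomposition, the experiment is equivalent to observing $\sqrt{\lambda_j}Z_j+G_j$ for $j\le n$. Here $Z=OX$, the $\lambda_j$ are the eigenvalues of $A^\top A$, and $O$ is an independent Haar matrix.

**Part (a).** The channel $z\mapsto(\lambda,\sqrt\lambda z+G)$, with $\lambda\sim\nu$, is admissible and has $\psi=\psi_\nu$. So Theorem 1 proves (a) when the $\lambda_j$ are i.i.d. from $\nu$.

For a general spectrum, sort both it and an independent i.i.d. sample from $\nu$. Their expected $\ell^1$ distance is $o(n)$. Apply (5), using their coordinatewise maximum as the third experiment.

**Part (b).** By passing to almost surely convergent subsequences and using bounded convergence, we may assume that the spectra are deterministic.

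Let $r_j=\mathbb E\operatorname{Var}(Z_j\mid\text{data})$, so that $\mathrm{mmse}_n=n^{-1}\sum_jr_j$. If all $\lambda_j$ with $j$ in a set $B$ are increased by a common amount, the information is concave in that amount, with derivative $\frac12\sum_{j\in B}r_j$.

Below, $\nu'$ is a perturbation of $\nu$ and $v'$ is a minimizer for $F(\nu')$. As $W_1(\nu',\nu)\to0$, we have $\psi_{\nu'}\to\psi_\nu$ uniformly. Hence every limit point of $v'$ lies in $[v_-,v_+]$.

*Lower bound.* Increase every eigenvalue by $h$. Concavity and (a) give
$$\liminf_n\mathrm{mmse}_n\ge\frac2h\big(F(\nu')-F(\nu)\big)\ge\frac1h\int\log\Big(1+\frac{hv'}{1+\lambda v'}\Big)d\nu.$$
Letting $h\downarrow0$ gives the lower bound $M(v_-)$.

*Upper bound away from zero.* Let $\eta>0$ not be an atom of $\nu$. Decrease every eigenvalue above $\eta$ by $h<\eta$. Use concavity and the inequality $F(\nu)-F(\nu')\le\psi_\nu(v')-\psi_{\nu'}(v')$, and let $h\downarrow0$. This gives
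$$\limsup_n\frac1n\sum_{\lambda_j>\eta}r_j\le\int_{\lambda>\eta}\frac{v_+}{1+\lambda v_+}\,d\nu.\tag{12}$$

*Upper bound near zero.* Fix $c>0$ with $\nu((c,\infty))>0$. We claim that
$$\limsup_n\ \max_{j:\lambda_j\le c}r_j\le v_+.\tag{13}$$
Let $j$ attain the maximum; there is nothing to prove if no such index exists. Fix $0<\varepsilon<\nu((c,\infty))$, and let $B$ index the $\lceil\varepsilon n\rceil$ largest eigenvalues. Lower these eigenvalues to $\tau\in(0,c)$, and lower $\lambda_j$ to zero. Denote the new errors by $\tilde r$. Then $r_j\le\tilde r_j$.

Fix $a\in B$. If observation $a$ is also removed, coordinates $a$ and $j$ become exchangeable. Their common error $\bar r$ is at least $\tilde r_j$.

The difference $\bar r-\tilde r_a$ is the squared $L^2$ change in the posterior mean of $Z_a$ caused by observation $a$. That observation carries information at most $\tau\mathbb EZ_a^2/2$. Truncating at level $L$ and using Pinsker's inequality gives
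$$\sqrt{\bar r-\tilde r_a}\le\|Z_a\mathbf 1_{|Z_a|>L}\|_2+L\sqrt{\tau\,\mathbb EZ_a^2}.$$
The variables $Z_a^2$ are uniformly integrable because the variables $|X|^2/n$ are. Hence $r_j\le\tilde r_a+o(1)$ as $\tau\downarrow0$, uniformly in large $n$.

Finally, compare strengths $\tau$ and $0$ on $B$. Let $\nu'$ be $\nu$ with its top $\varepsilon$ mass moved to zero. Symmetry within $B$, concavity and (a) give
$$\frac{\varepsilon\tau}2\limsup_n\tilde r_a\le\frac\varepsilon2\log(1+\tau v').$$
So $\limsup_n\tilde r_a\le v'$. Letting $\tau\downarrow0$ and then $\varepsilon\downarrow0$ proves (13). Combining (12) with (13) and letting $\eta\downarrow0$ gives the upper bound $M(v_+)$.

*Uniqueness.* For the design $\sqrt\beta A$, the limit in (a) is concave in $\beta$. Each minimizer $v$ supplies the supergradient $\frac12\int\lambda v/(1+\beta\lambda v)\,d\nu$, which is strictly increasing in $v$. So the minimizer is unique at every point of differentiability, and hence for all but countably many $\beta$.

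**Part (c).** By the law of large numbers, the source has a profile with $i(s)=I(X_1;\sqrt sX_1+G)$. Here $0<2i'(s)\le\rho/(1+s\rho)$. Take $K$ as in Lemma 6, with $\psi=\psi_\nu$. For positive $s$ and $v$, equations (2) say exactly that $\partial_sK=\partial_vK=0$, and they force $v\le\rho$.

By concavity of $e^{2\psi_\nu}$, the equation $\partial_vK=0$ implies that $v$ maximizes $K(s,\cdot)$. So every solution has $K\ge F(\nu)$.

Conversely, let $v$ be a minimizer in (a), and choose $s>0$ with $\partial_vK(s,v)=0$. Then
$$F(\nu)\le\max_uK(s,u)=K(s,v)\le\sup_{s'}K(s',v)=F(\nu).$$
Hence $\partial_sK(s,v)=0$. Since $i'(s)>0$, this forces $v>0$. Thus $(s,v)$ solves (2) and attains $F(\nu)$. ∎

**Comparison with [9].** The potential there is
$$i(s)-\frac12\int_0^r\mathcal R(z)\,dz-\frac{sr}2,$$
where $\mathcal R$ is the R-transform of the law of $-\lambda$. It is evaluated at solutions of $r=2i'(s)$ and $s=-\mathcal R(r)$. For $r=M(v)$ we have $\mathcal R(r)=1/v-1/r$, and differentiation verifies
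$$\int_0^r\mathcal R(z)\,dz=\frac rv-1-2\psi_\nu(v)-\log\frac rv.$$
So their equations are (2), and their potential equals $K(s,v)$ at each solution.

## 7. Proof of Theorem 3

**The profile exists.** The process $T_j=\sqrt sX_j+G_j$ is stationary and ergodic. Let $p_n$ be the density of $(T_1,\dots,T_n)$ relative to standard Gaussian measure. Then $\mathbb E\log p_n\le ns\rho/2$, where $\rho=\mathbb EX_1^2$.

We use the Shannon–McMillan–Breiman theorem for densities [25]. It states that if a stationary ergodic process has finite relative entropy rate with respect to an i.i.d. law, then $n^{-1}\log p_n$ converges to that rate in $L^1$. Since
$$\iota(X;T)=\sum_{j\le n}\Big(\frac s2X_j^2+\sqrt sX_jG_j\Big)-\log p_n(T),$$
the ergodic theorem now gives a profile.

**The dimension in terms of $i$.** Take $s=4^b$. Then $I(X;T\mid[X]_b)\le n/2$, so $I(X;T)\le H([X]_b)+n/2$.

In the other direction, the integer $\lfloor T_j\rfloor-2^b[X_j]_b$ has absolute value at most $|G_j|+2$. Its entropy is therefore bounded by an absolute constant, and $H([X]_b\mid T)\le Cn$.

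Thus $|i(4^b)-\bar H([X]_b)|\le C$. Since $i$ is monotone,
$$\underline d=\liminf_{s\to\infty}\frac{2i(s)}{\log s}\le1.$$
By Lemma 6, $i(s)\le i(1/v)+\frac12\log\max(1,sv)$. Therefore
$$i(1/v)-\tfrac12\log2\le R(v)\le i(1/v),\qquad\text{and so}\qquad\underline d=\liminf_{v\downarrow0}\frac{2R(v)}{\log(1/v)}.\tag{14}$$

**The threshold.** Put $\beta=\sigma^{-2}$. The minimizers in Theorem 2 are those of
$$L_\beta(v)=R(v)+\frac12\int\log\frac{1+\beta\lambda v}{1+\beta\lambda\rho}\,d\nu.$$
We have $L_\beta(\rho)=R(\rho)=0$. For $0<v\le\rho$, as $\beta\to\infty$ the value $L_\beta(v)$ decreases to
$$L_\infty(v)=R(v)+\frac\delta2\log\frac v\rho.$$

Suppose $\delta<\underline d$. By (14), $L_\infty(v)\to\infty$ as $v\downarrow0$, and $R(0)=\infty$. So all minimizers exceed some $v_0>0$ that does not depend on $\beta$. Theorem 2(b) gives $\liminf_n\mathrm{mmse}_n\ge(1-\delta)v_0>0$.

Suppose $\delta>\underline d$. By (14), $\inf L_\infty=-\infty$, so $\min L_\beta\to-\infty$. But $L_\beta\ge\frac12\log(\varepsilon/\rho)$ on $[\varepsilon,\rho]$, because $R\ge0$. Hence $v_+\to0$. Theorem 2(b) gives $\limsup_n\mathrm{mmse}_n\le v_+\to0$. ∎

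## 8. Proof of Theorem 4

**Part (a).** By left invariance, we may write $A=UA'$, where $A'$ has the law of $A$ and $U$ is an independent Haar matrix in $O(m)$. Regard $X'=A'X\in\mathbb R^m$ as a source with side information $(S,A')$.

The variable $|X'|^2$ has the law of $|X|^2\sum_j\lambda_j\theta_j^2$, where $\theta$ is an independent uniform unit vector. Write $\theta=G/|G|$. Truncating the $\lambda_j$ and using the law of large numbers shows that $\sum_j\lambda_j\theta_j^2\to\int\lambda\,d\nu$ in probability. The means also converge, so $|X'|^2/m\to\rho'$ in $L^1$.

By Theorem 2(a), applied to $\sqrt sA'$, the source $X'$ has a profile with information function
$$s\longmapsto\frac1\alpha\min_{0\le u\le\rho}\Big\{R(u)+\frac12\int\log(1+su\lambda)\,d\nu\Big\}.$$
Also $\iota(X';Y\mid S,A',U)=\iota(X;Y\mid S,A)$. Theorem 1, applied to $X'$ and $U$, gives (3).

**Part (b).** Let $T=\sqrt s\,\varphi(AX)+G$. Then
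$$\iota(\varphi(AX);T\mid S,A)=\iota(X;T\mid S,A).$$
The channel $\sqrt s\,\varphi(z)+G$ is admissible, so (a) gives the information function.

It remains to check the second moment. The coordinates of $AX=UX'$ are exchangeable. By the explicit density of spherical marginals, any two of them converge in total variation to independent $N(0,\rho')$ variables. A variance computation therefore gives the law of large numbers for $\min(\varphi^2,L)$, for every $L$.

The squared coordinates are uniformly integrable, so we may let $L\to\infty$. This gives $|\varphi(AX)|^2/m\to\mathbb E\varphi(\sqrt{\rho'}G)^2$ in $L^1$. ∎
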